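\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{Dimension reduction in $L_1$ \\ with distortion $o(\sqrt{\log n})$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every $n$-point subset of $L_1$ embeds into $\ell_1^d$
with distortion $O\big(\sqrt{\log n}\,(\log\log d/\log d)^{1/4}\big)$
whenever $(\log n)^C\le d\le n$. In particular, polylogarithmic
dimension suffices for distortion $o(\sqrt{\log n})$, where the
published bounds need dimension $n^{1-o(1)}$. Together with the lower
bound of Brinkman and Charikar~\cite{bc}, this determines the logarithm
of the optimal dimension, for every distortion below $\sqrt{\log n}$, up
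to squaring and a logarithmic factor. A corollary is a partial converse
to the theorem of Lee and Naor~\cite{ln} on embedding the diamond graphs
into $L_p$.
\end{abstract}

\section{Distortion, dimension, and the diamond bound}

Let $D(n,d)$ be the least $D$ such that every $n$-point subset of $L_1$
embeds into $\ell_1^d$ with distortion at most $D$. We write
$a\lesssim b$ for $a=O(b)$, always with a universal constant. Brinkman
and Charikar~\cite{bc} used the diamond graphs to prove that for
$d\ge2$,
\begin{equation}\label{eq:bc}
D(n,d)\gtrsim\sqrt{\log n/\log d}.
\end{equation}
Lee and Naor~\cite{ln} deduced this from an estimate in $L_p$,
$1<p\le2$: there the $k$th diamond graph, which has about $4^k$
vertices, needs distortion $\sqrt{1+(p-1)k}$.

The upper bounds in the literature sit at the two ends of the range of
$d$. Dimension $O(n/\varepsilon^2)$ suffices for distortion
$1+\varepsilon$~\cite{nr}, and dimension $O(n/D)$ for distortion $D$
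(Andoni, Naor and Neiman; see~\cite{survey}). At the other end one
passes through Hilbert space. The embedding of Chang, Naor and
Ren~\cite{cnr}, which builds on~\cite{arv}, gives
$D(n,O(\log n))\lesssim\sqrt{\log n}$ when combined
with~\cite{jl,flm}, and the diamond graphs show that this route can do
no better. The recent subpolynomial dimension reduction in
$L_p$~\cite{oaiLp} is for fixed $p>1$. These results do not say whether
$D(n,d)$ is still of order $\sqrt{\log n}$ at $d=n^{0.99}$. We show that
it decays like a power of $\log d$, starting from polylogarithmic $d$.

\begin{theorem}\label{thm:main}
There is a constant $C$ such that if $n\ge3$ and $(\log n)^C\le d\le n$,
then every $n$-point subset of $L_1$ embeds into $\ell_1^d$ with
distortion at most
$$
C\sqrt{\log n}\left(\frac{\log\log d}{\log d}\right)^{1/4}.
$$
\end{theorem}

It follows that the quantity $(\log n)/D^2$, which comes from the
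diamond graphs, controls the dimension from above as well as from below.

\begin{corollary}
Let $2\le A\le\sqrt{\log n}$, and let $d$ be the least dimension for
which $D(n,d)\le\sqrt{\log n}/A$. Then
$$
A^2+\log\log n\ \lesssim\ \log d\ \lesssim\ A^4\log A+\log\log n.
$$
\end{corollary}

\begin{proof}
The lower bound follows from \eqref{eq:bc} and a volume comparison for
$n$ equidistant points. For the upper bound, choose $d'$ so that
$\log d'$ is a large multiple of $A^4\log A+\log\log n$. If $d'\le n$,
apply Theorem~\ref{thm:main}. Otherwise use the isometric embedding into
$\ell_1^{n^2}$~\cite{ball}.
\end{proof}

Reversing the passage from $L_p$ to $\ell_1^d$ in~\cite{ln} gives an
upper bound to set against their lower bound of order
$(p-1)^{1/2}\sqrt{\log n}$.

\begin{corollary}
There is a constant $c>0$ such that if
$1/\log n\le p-1\le c/\log\log n$, then every $n$-point subset of $L_1$
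embeds into $L_p$ with distortion
$O\big(((p-1)\log\frac1{p-1})^{1/4}\sqrt{\log n}\big)$.
\end{corollary}

\begin{proof}
Take $d=\lfloor e^{1/(p-1)}\rfloor$. The norms of $\ell_1^d$ and
$\ell_p^d$ then differ by a factor of at most $e$.
\end{proof}

Theorem~\ref{thm:main} falls short of matching \eqref{eq:bc}. The
exponent of $\log d$ is $1/4$ rather than $1/2$, and the theorem says
nothing about distortion below $(\log n)^{1/4}$.

The coordinates of our embedding are independent copies of one random
function; compare~\cite{sch,oaiLp}. We sort pairs of points by how fast
balls grow at the scale of the pair, as in measured
descent~\cite{klmn}. Where the growth is fast we use random cuts,
smoothed at a finer scale. The smoothing combines Bessel's inequality
with a nonlinear rounding of the coordinates, an idea that we take from
recent work on Lipschitz extension and metric cotype in
$L_1$~\cite{naor,cwx,oaiCotype}. Where the growth is slow we perturb a
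linear function from coarse scales to fine ones, so that its partial
derivatives seldom change sign. Monotone constructions of this kind were
used for planar metrics in~\cite{sid,oaiPlanar}. Here the perturbations
are Gaussian and proportional to the current derivative, so the
derivative stays bounded in mean however many scales there are. The
proof does not use the results of~\cite{arv,cnr}.

\section{Proof}

Let $X\subseteq L_1$ have $n$ points. Approximating by rational step
functions and writing integers in unary, we may assume, at the cost of a
factor $2$ in the distortion, that $X\subseteq\{0,1\}^N$. For weights
$w\in(0,\infty)^N$ put $\|v\|_w=\sum_iw_i|v_i|$ and
$|v|_w=(\sum_iw_iv_i^2)^{1/2}$. Thus $|v|_w^2\le\|v\|_w$ when
$\|v\|_\infty\le1$. We drop $w$ from all notation when $w\equiv1$.

For $u\in[0,1]^N$ and $\lambda>0$ define
$$
H^w_\lambda(u)=\log\sum_{z\in X}e^{-\lambda\|u-z\|_w},\qquad
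q^w_\lambda(u)=H^w_{\lambda/4}(u)-H^w_\lambda(u).
$$
One should think of $q^w_\lambda$ as the growth rate of balls at radius
$1/\lambda$. The function $H^w_\lambda(u)$ is nonincreasing in
$\lambda$, and it lies between $-\lambda\dist_w(u,X)$ and $\log n$.
Since $z$ is a vertex of the cube, $u\mapsto\|u-z\|_w$ is affine on
$[0,1]^N$, with partial derivatives $w_k(1-2z_k)$. Hence $H^w_\lambda$
is smooth and
\begin{equation}\label{eq:H}
|\partial_kH^w_\lambda|\le\lambda w_k,\qquad
|\partial_k\partial_lH^w_\lambda|\le\lambda^2w_kw_l.
\end{equation}
Everything rests on the following smoothing of the identity map.

\begin{lemma}\label{lem:gibbs}
For all $w$ and $\lambda$ there is a smooth map
$M=M^w_\lambda:[0,1]^N\to[0,1]^N$ such that
$\|M(u)-u\|_w\le2q^w_\lambda(u)/\lambda$ and
$$
|\partial_kM|_w\le2\sqrt\lambda\,w_k,\qquad
|\partial_k\partial_lM|_w\le2\lambda^{3/2}w_kw_l,\qquad
\|\partial_kM\|_\infty\le\lambda w_k/2.
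$$
\end{lemma}

\begin{proof}
Let $\gamma_1,\dots,\gamma_N$ be independent standard Gaussians and put
$$
\Psi(u)=\log\sum_{z\in X}\exp\Big(\frac12\sum_i\sqrt{\lambda w_i}\,
\gamma_iz_i-\lambda\|u-z\|_w\Big).
$$
Write $\langle\cdot\rangle$ for the average over $z$ with probabilities
proportional to the summands, and set $M(u)=\E\langle z\rangle$. Since
$\partial\Psi/\partial\gamma_i=\frac12\sqrt{\lambda w_i}\langle z_i\rangle$,
Gaussian integration by parts gives
$$
\sqrt{w_i}\,M_i(u)=2\lambda^{-1/2}\,\E[\gamma_i\Psi(u)].
$$
The bounds \eqref{eq:H} also hold for $\Psi$. Differentiating the last
identity in $u$ and applying Bessel's inequality yields the first two
derivative bounds. The third follows from
$\partial_kM_i=2\lambda w_k\,\E\operatorname{Cov}(z_i,z_k)$.

Now let $\Delta=\langle\|u-z\|_w\rangle$, and let $S$ be the entropy of
the measure $\langle\cdot\rangle$. Then
$$
\Psi=\sum_i\gamma_i\frac{\partial\Psi}{\partial\gamma_i}-\lambda\Delta+S.
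$$
Jensen's inequality gives $\E\Psi\ge H^w_\lambda(u)$, and the Gibbs
variational principle gives $S\le\lambda\Delta/4+H^w_{\lambda/4}(u)$.
Since $\operatorname{Var}(z_i)\le\langle|z_i-u_i|\rangle$, another
integration by parts gives
$$
\E\sum_i\gamma_i\frac{\partial\Psi}{\partial\gamma_i}
=\frac\lambda4\sum_iw_i\,\E\operatorname{Var}(z_i)\le\frac\lambda4\,\E\Delta.
$$
Therefore $\frac\lambda2\E\Delta\le q^w_\lambda(u)$. Finally,
$\|M(u)-u\|_w\le\E\Delta$.
\end{proof}

Rounding turns the Euclidean bound on the derivative into an $\ell_1$
bound.

\begin{lemma}\label{lem:round}
For every $\lambda>0$ there is a map $P_\lambda:X\to[0,1]^N$ such that
$\|P_\lambda(x)-x\|\le4q_\lambda(x)/\lambda$ and, with $\delta=\|x-y\|$
and $v=P_\lambda(x)-P_\lambda(y)$,
$$
\|v\|_\infty\le\min\{1,\lambda\delta\},\qquad
\|v\|\le\delta\min\{1,\lambda\delta\}+12\,\delta\sqrt{q_\lambda(x)+q_\lambda(y)}.
$$
\end{lemma}

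\begin{proof}
Apply to each coordinate of $M=M_\lambda$ the function that is $0$ on
$[0,\frac14]$, is $1$ on $[\frac34,1]$, and is affine in between. It is
$2$-Lipschitz and fixes $0$ and $1$, which gives the first two claims.
Let $I$ be the set of $i$ with $|M_i(x)-x_i|>\frac14$ or
$|M_i(y)-y_i|>\frac14$. Then
$|I|\le8(q_\lambda(x)+q_\lambda(y))/\lambda$, and the coordinates in $I$
contribute at most
$2\sqrt{|I|}\,|M(x)-M(y)|\le4\delta\sqrt{\lambda|I|}$ to $\|v\|$.
Outside $I$ we have $v_i=x_i-y_i$, so at most $\delta$ of those
coordinates are nonzero.
\end{proof}

Fix an integer $T$ and a real number $m$. Put $K=4^T$, $G=(\log n)/m$
and $\eta=2^{-15}$. We assume that
\begin{equation}\label{eq:par}
3\le m\le T\le\log n,\qquad K\ge C_0\max\{\log n,\,e^{3m}\},
\end{equation}
where $C_0$ is a sufficiently large constant. In particular
$1\le G\le K/C_0$. A \emph{scale} is a number $s=K^j\le N$ with $j$ a
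nonnegative integer. Set
$$
Q_s(u)=H_{1/(K^4s)}(u)-H_{K^3/s}(u),\qquad
Y_s=\{x\in X:\ Q_s(x)\le G\}.
$$
Since $0\le H_\lambda\le\log n$ on $X$, telescoping gives
\begin{equation}\label{eq:tel}
\sum_sQ_s(x)\le7\log n\qquad(x\in X).
\end{equation}
A pair of distinct points $x,y\in X$ \emph{has scale $s$} if
$s\le\|x-y\|<Ks$. It is \emph{light} if both $x$ and $y$ are within
distance $\eta\|x-y\|$ of $Y_s$, and \emph{heavy} otherwise.

We construct one random function for each kind of pair. Recall that
$\|Z\|_{\psi_1}=\inf\{B>0:\E e^{|Z|/B}\le2\}$ is a norm. We also use the
fact that if $Z_2$ is symmetric given $Z_1$, then
\begin{equation}\label{eq:sym}
\E|Z_1+Z_2|=\E\max\{|Z_1|,|Z_2|\}.
\end{equation}

\begin{lemma}\label{lem:heavy}
There is a symmetric random function $f:X\to\R$ such that for all
$x,y\in X$,
$$
\E|f(x)-f(y)|\lesssim\sqrt{\frac{m\log n}T}\,\|x-y\|,\qquad
\|f(x)-f(y)\|_{\psi_1}\lesssim K^4\|x-y\|,
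$$
and $\E|f(x)-f(y)|\gtrsim\|x-y\|$ for every heavy pair.
\end{lemma}

\begin{proof}
Let $b_s(x)=\min\{\dist(x,Y_s),Ks\}$, where $\dist(x,\emptyset)=\infty$.
Let $\beta:\R\to[0,1]$ be $2$-Lipschitz, equal to $1$ on $[1,2]$, and
zero outside $(\frac12,4)$. For every scale $s$ and every power of two
$r\in[\eta s/2,Ks]$, make the following choices, all independently:
$\lambda$ is uniform among the $T$ powers of four in $(K/s,K^2/s]$,
$\theta$ is uniform in $[0,2\pi]$, and $\xi_1,\dots,\xi_N$ are Poisson
with mean $1/r$. Define
$$
f_{s,r}(x)=r\,\beta\Big(\frac{b_s(x)}r\Big)
\cos\big(\theta+\xi\cdot P_\lambda(x)\big),\qquad f=\sum_{s,r}f_{s,r}.
$$
(This is a version of the truncation of $L_1$ metrics in~\cite{mn}.) The
summands are independent and symmetric. If $\beta(b_s(x)/r)\ne0$ then
$Q_s(x)>G$. By \eqref{eq:tel}, for a given $x$ this happens for at most
$7m$ scales, each with at most three values of $r$.

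Fix $x\ne y$, and let $\delta$ and $v$ be as in Lemma~\ref{lem:round}.
Write $f_{s,r}(x)-f_{s,r}(y)=Z'_{s,r}+Z''_{s,r}$, where
$$
Z'_{s,r}=r\Big(\beta\Big(\frac{b_s(x)}r\Big)-\beta\Big(\frac{b_s(y)}r\Big)\Big)
\cos\big(\theta+\xi\cdot P_\lambda(x)\big).
$$
The $Z'_{s,r}$ are independent, symmetric and bounded by $2\delta$, and
at most $42m$ of them are nonzero. So their sum has $L_1$ norm
$O(\sqrt m\,\delta)$ and is bounded by $84m\delta$.

The term $Z''_{s,r}$ vanishes unless $\beta(b_s(y)/r)\ne0$, and
$|Z''_{s,r}|\le\min\{2r,\ r\sum_i\xi_i|v_i|\}$. The sum of $q_\lambda$
over the $T$ possible values of $\lambda$ is at most $Q_s$. Hence, by
Lemma~\ref{lem:round},
$$
\E|Z''_{s,r}|\le\min\Big\{2Ks,\ \delta,\ \frac{K^2\delta^2}s\Big\}
+12\,\delta\sqrt{\frac{Q_s(x)+Q_s(y)}T}.
$$
The first term sums to $O(\delta)$ over all scales. By \eqref{eq:tel}
and Cauchy--Schwarz, the second sums to $O(\delta\sqrt{m\log n/T})$ over
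any $7m$ scales. As $T\le\log n$, this proves the first bound.

For the second bound, note that $r\|v\|_\infty$ and $\|v\|$ are both at
most $B=K^3\delta$. Given $\lambda$,
$$
\E\exp\Big(\frac rB\sum_i\xi_i|v_i|\Big)
=\exp\Big(\frac1r\sum_i\big(e^{r|v_i|/B}-1\big)\Big)\le e^{2\|v\|/B}\le e^2.
$$
So $\|Z''_{s,r}\|_{\psi_1}\lesssim K^3\delta$, and there are at most
$21m\lesssim K$ nonzero terms.

Finally, let $x,y$ be a heavy pair of scale $s$, say with
$b_s(x)\ge\eta\delta$. Choose $r$ with $r\le b_s(x)<2r$, and put
$W=\xi\cdot v$. Averaging over $\theta$ gives
$$
\E|f_{s,r}(x)-f_{s,r}(y)|=\frac{2r}\pi\,\E\big|e^{iW}-\beta(b_s(y)/r)\big|
\ge\frac{2r}\pi\,\E\sin^2W.
$$
On $X$, the map $P_\lambda$ moves points by at most
$4(\log n)/\lambda\le s/100$. Thus
$|v|\ge\sqrt\delta-2\sqrt{s/100}\ge\sqrt{\delta/2}$. Since
$1-\cos2t\ge t^2$ on $[-1,1]$, we get, given $\lambda$,
$$
2\,\E\sin^2W\ge1-|\E e^{2iW}|
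=1-\exp\Big(-\frac1r\sum_i(1-\cos2v_i)\Big)\ge1-e^{-\delta/(2r)}.
$$
So this summand contributes $\gtrsim\min\{r,\delta\}\ge\eta\delta/2$,
and \eqref{eq:sym} finishes the proof.
\end{proof}

For the light pairs we first treat a single scale, with arbitrary
weights. Call $u\in[0,1]^N$ \emph{active at scale $s$} if
$Q_s(u)\ge2^{-14}$ and $\dist(u,X)\le K^5s$.

\begin{lemma}\label{lem:hilbert}
For every scale $s$ and every $w\in[1/K,K]^N$ there is a smooth map
$\Phi:[0,1]^N\to\ell_2$ with the following properties.
\begin{enumerate}
\item[(i)] $\Phi$ and its first derivatives vanish at points that are
not active at scale $s$.
\item[(ii)] $|\partial_k\Phi|\lesssim w_k\sqrt{\min\{Q_s,G\}}$,
\ $|\Phi|\le K^4s$, \ and \ $|\partial_k\partial_l\Phi|\le K^5/s$.
\item[(iii)] If the pair $x,y$ has scale $s$, if $x',y'\in Y_s$, and if
$\kappa\in[\frac12,2]$, then
$$
600\,|\Phi(x)-\kappa\Phi(y)|\ge\|x-y\|_w-100\|x-x'\|_w-100\|y-y'\|_w.
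$$
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda_0=1/(K^3s)$ and $J_\lambda=H^w_{\lambda_0}-H^w_\lambda$.
Since $\|\cdot\|/K\le\|\cdot\|_w\le K\|\cdot\|$, we have
$J_\lambda\le Q_s$ for $\lambda\le K^2/s$.

For $v\in\R^N$ let
$\Theta(v)=e^{-|v|^2/2}(v^\nu/\sqrt{\nu!})_\nu\in\ell_2$, where $\nu$
runs over all multi-indices. Then
$\Theta(v)\cdot\Theta(v')=e^{-|v-v'|^2/2}$. So $\Theta$ takes unit
values, and its first and second derivatives in unit directions have
norm at most $2$. Let $\widetilde M_\lambda$ be the map whose $i$th
coordinate is $\sqrt{w_i}$ times that of $M^w_\lambda$. Fix a smooth
$\alpha:\R\to[0,1]$ that is $0$ on $(-\infty,1]$ and $1$ on
$[2,\infty)$. Let $\Phi$ be the orthogonal direct sum of the maps
$$
\Phi_{\lambda,a}=\frac a\lambda\;\alpha\Big(\frac{q^w_{\lambda/4}}a\Big)
\Big(1-\alpha\Big(\frac{J_\lambda}{3G}\Big)\Big)\;
\Theta\Big(\sqrt{\lambda/a}\;\widetilde M_\lambda\Big),
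$$
over the powers of four $\lambda\in[16\lambda_0,K^2/s]$ and the powers
of two $a\in[2^{-14},6G]$.

A summand and its derivatives vanish at $u$ unless
\begin{equation}\label{eq:on}
a<q^w_{\lambda/4}(u)\le J_\lambda(u)<6G.
\end{equation}
This implies (i), because $J_\lambda\le Q_s$ and
$J_\lambda(u)\ge(\lambda-\lambda_0)\dist_w(u,X)$.

By \eqref{eq:H}, Lemma~\ref{lem:gibbs} and the product rule,
$$
|\partial_k\Phi_{\lambda,a}|\lesssim w_k\Big(1+\frac aG+\sqrt a\Big)
\lesssim w_k\sqrt a.
$$
For fixed $\lambda$, the values of $a$ satisfying \eqref{eq:on} sum to
at most $2q^w_{\lambda/4}(u)$. The sum of $q^w_{\lambda/4}(u)$ over
those $\lambda$ with $J_\lambda(u)<6G$ telescopes, and is at most
$\min\{Q_s(u),6G\}$. This gives the first bound in (ii). Each of the
three nonconstant factors of $\Phi_{\lambda,a}$ has norm at most $1$,
first derivatives $O(K\lambda)$ and second derivatives
$O(K^2\lambda^2)$. Thus $|\Phi_{\lambda,a}|\le a/\lambda$ and
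$|\partial_k\partial_l\Phi_{\lambda,a}|\lesssim aK^2\lambda$. Summing
these gives $O(GK^3s)$ and $O(GK^4/s)$, which proves the rest of (ii).

For (iii), let $\delta=\|x-y\|_w\in[s/K,K^2s]$. We may assume that
$\|x-x'\|_w$ and $\|y-y'\|_w$ are at most $\delta/100$. Call $\lambda$
\emph{good} if $q^w_\lambda(x)$ and $q^w_\lambda(y)$ are at most
$\lambda\delta/16$. In that case $M^w_\lambda$ moves $x$ and $y$ by at
most $\delta/8$ in $\|\cdot\|_w$. Since $|x-y|_w=\sqrt\delta$, it
follows that
\begin{equation}\label{eq:good}
\sqrt\delta/4\le|\widetilde M_\lambda(x)-\widetilde M_\lambda(y)|
\le2\sqrt\lambda\,\delta,
\end{equation}
so $\lambda\delta\ge1/64$. On the other hand, for
$4\lambda_0\le\lambda\le K^2/s$ we have
$$
q^w_\lambda(x)\le q^w_\lambda(x')+\tfrac54\lambda\|x-x'\|_w\le G+\lambda\delta/80,
$$
and likewise for $y$. So the power of four with
$20G\le\lambda\delta<80G$ is good.

Let $\lambda$ be the smallest good power of four. Then
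$1/64\le\lambda\delta<80G$, so $\lambda\in[16\lambda_0,K^2/s]$. As
$\lambda/4$ is not good, $q^w_{\lambda/4}>\lambda\delta/64$ at one of
the two points, say at $x$. Also
$J_\lambda(x)\le G+2\lambda\|x-x'\|_w\le3G$. Take the power of two $a$
with $\lambda\delta/256<a\le\lambda\delta/128$. Both cutoff factors of
$\Phi_{\lambda,a}$ equal $1$ at $x$, so
$|\Phi_{\lambda,a}(x)|>\delta/256$. By \eqref{eq:good}, the values of
$\Theta(\sqrt{\lambda/a}\,\widetilde M_\lambda)$ at $x$ and $y$ have
inner product at most $e^{-4}$. Hence $\Phi_{\lambda,a}(x)$ is at
distance at least $\delta/300$ from every multiple of
$\Phi_{\lambda,a}(y)$. If the roles of $x$ and $y$ are reversed, we lose
only the factor $\kappa\ge\frac12$.
\end{proof}

Adding Gaussian projections of these maps over all scales, with
$w\equiv1$, would cost $\sqrt{\log n}$. We avoid this by taking the
weights at each scale from the gradient of the function built so far.

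\begin{lemma}\label{lem:light}
There is a random function $f:X\to\R$ such that for all $x,y\in X$,
$$
\E|f(x)-f(y)|\lesssim\sqrt{G\log m}\,\|x-y\|,\qquad
\|f(x)-f(y)\|_{\psi_1}\lesssim K^4\|x-y\|,
$$
and $\E|f(x)-f(y)|\gtrsim\|x-y\|$ for every light pair.
\end{lemma}

\begin{proof}
Fix a residue class modulo $13$, and let $s_1>s_2>\cdots$ be the scales
$K^j$ with $j$ in that class. Put $\varepsilon=1/(C_1\sqrt{2G\log m})$,
where $C_1\ge1$ is a large constant. We define smooth random functions
$F_t$ on $[0,1]^N$, starting from $F_0(u)=\sum_iu_i$. Given $F_{t-1}$,
write $s=s_t$ and $\tau=1/(K^5s)$. For $z\in X$ set
$$
w^z_k=\min\Big\{K,\ |\partial_kF_{t-1}(z)|+\frac1K\Big\},\qquad
\chi_z(u)=\exp\Big(-\frac{\tau\|u-z\|+H_\tau(u)}2\Big).
$$
Then $\sum_z\chi_z^2=1$, $|\partial_k\chi_z|\le\tau\chi_z$ and
$|\partial_k\partial_l\chi_z|\le2\tau^2\chi_z$. Let $\Phi_z$ be the map
of Lemma~\ref{lem:hilbert} for $s$ and $w^z$. Let $\Gamma_z$ be a fresh
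sequence of independent standard Gaussians for each $z$, and put
$$
F_t=F_{t-1}+g_t,\qquad
g_t(u)=\varepsilon\sum_{z\in X}\chi_z(u)\;\Gamma_z\cdot\Phi_z(u).
$$
A Gaussian projection of $\Theta$ is almost surely an entire function
that can be differentiated term by term. So $g_t$ is smooth, and given
the past it is a centered Gaussian process. Let $F$ be the last $F_t$.

\medskip\noindent\emph{The variance of one step.}
Fix $u$ and $k$, and consider the martingale
$\rho_t=\partial_kF_t(u)$, with $\rho_0=1$. Put
$\sigma_t=C_1\varepsilon\sqrt{\min\{Q_{s_t}(u),G\}}$ if $u$ is active at
scale $s_t$, and $\sigma_t=0$ otherwise. We have
$\tau|\Phi_z|\le1/K\le w^z_k$, and $\min\{Q_{s_t},G\}\ge2^{-14}$ at
active points. So by (i) and (ii), if $C_1$ is large enough, the
conditional standard deviation of $\rho_t-\rho_{t-1}$ is at most
\begin{equation}\label{eq:sd}
\sigma_t\Big(\sum_z\chi_z(u)^2(w^z_k)^2\Big)^{1/2}
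\le\sigma_t\min\{K,\ |\rho_{t-1}|+e_t\},
\end{equation}
where
$$
e_t=\frac1K+\Big(\sum_z\chi_z(u)^2\,
|\partial_kF_{t-1}(z)-\partial_kF_{t-1}(u)|^2\Big)^{1/2}.
$$

We claim that $\E e_t^2\le4/K^2$ when $u$ is active at scale $s=s_t$. By
(ii), at every point of the cube, each second derivative of $g_j$ has
$L_2$ norm at most $2K^5/s_j$. Summing over $j<t$, each second
derivative of $F_{t-1}$ has $L_2$ norm at most $4/(K^8s)$. Thus
$\partial_kF_{t-1}(z)-\partial_kF_{t-1}(u)$ has $L_2$ norm at most
$4\|u-z\|/(K^8s)$. Under the probabilities $\chi_z(u)^2$, the distance
$\|u-z\|$ exceeds $\dist(u,X)+(\log n+h)/\tau$ with probability at most
$e^{-h}$. Hence $\sum_z\chi_z(u)^2\|u-z\|^2\le(K^6s)^2$, and the claim
follows.

\medskip\noindent\emph{Summing over the steps.}
We have
$$
\sum_{t:\ u\text{ active at }s_t}\min\{Q_{s_t}(u),G\}\le\log n+1+G\le3\log n.
$$
Indeed, the steps with $\dist(u,X)\le s_t/K^3$ involve disjoint ranges
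of $\lambda$, on which $-1\le H_\lambda(u)\le\log n$, and $u$ is active
at no more than one other step. So $\sigma_t\ne0$ for only $O(\log n)$
values of $t$, and
$$
\sigma_t^2\le\frac1{2\log m}\le\frac12,\qquad
\sum_t\sigma_t^2\le\frac{3m}{2\log m}.
$$
Let $\theta_t=e^{-1/(2\sigma_t^2)}$, read as $0$ if $\sigma_t=0$. Since
$h\mapsto e^{-1/(2h)}/h$ increases on $(0,\frac12]$, these bounds give
$\sum_t\theta_t\le3$.

For a standard Gaussian $\gamma$, the quantity $\E|\rho+h\gamma|$
increases with $h\ge0$, and
$$
\E|1+\sigma_t\gamma|=1+2\,\E(\sigma_t\gamma-1)_+\le1+\theta_t.
$$
So \eqref{eq:sd} and the claim yield
$$
\E|\rho_t|\le(1+\theta_t)\,\E|\rho_{t-1}|+\frac{2\sigma_t}K,\qquad
1+\E\rho_t^2\le(1+2\sigma_t^2)(1+\E\rho_{t-1}^2).
$$
By \eqref{eq:par}, it follows that for all $t$,
\begin{equation}\label{eq:mom}
\E|\rho_t|\le23,\qquad \E\rho_t^2\le2e^{3m}\le K/2.
\end{equation}
Also by \eqref{eq:sd}, the increments of $\rho_t$ are conditionally
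Gaussian with variances at most $\sigma_t^2K^2$, so
$\|\rho_t\|_{\psi_1}\lesssim K\sqrt m$. These estimates hold for all $u$
and $k$. Integrating along the segment from $x$ to $y$ gives
\begin{equation}\label{eq:up}
\E|F(x)-F(y)|\le23\|x-y\|,\qquad
\|F(x)-F(y)\|_{\psi_1}\lesssim K\sqrt m\,\|x-y\|.
\end{equation}

\medskip\noindent\emph{The lower bound.}
Since $\min\{K,|\rho|\}\ge\rho-\rho^2/K$ and $\E\rho_t=1$, the bounds
\eqref{eq:mom} at $u=z$ show that at every step,
\begin{equation}\label{eq:w}
1/2\le\E w^z_k\le24.
\end{equation}
Let $x,y$ be a light pair of scale $s_t$, and pick $x',y'\in Y_{s_t}$
within distance $\eta\|x-y\|$ of $x$ and $y$ respectively. By
\eqref{eq:sym}, $\E|F(x)-F(y)|\ge\E|g_t(x)-g_t(y)|$. The ratios
$\kappa_z=\chi_z(y)/\chi_z(x)$ lie in $[\frac12,2]$, because
$\tau\|x-y\|\le K^{-4}$. Conditioning on the past, and then using
Jensen's inequality, (iii) and \eqref{eq:w},
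\begin{align*}
\E|g_t(x)-g_t(y)|
&=\sqrt{\frac2\pi}\;\varepsilon\,\E\Big(\sum_z\chi_z(x)^2\,
|\Phi_z(x)-\kappa_z\Phi_z(y)|^2\Big)^{1/2}\\
&\gtrsim\varepsilon\sum_z\chi_z(x)^2\,
\E\big[\|x-y\|_{w^z}-100\|x-x'\|_{w^z}-100\|y-y'\|_{w^z}\big]\\
&\ge\varepsilon\Big(\frac12-4800\,\eta\Big)\|x-y\|\ \ge\ \frac\varepsilon4\|x-y\|.
\end{align*}
Now choose the residue class uniformly at random and let
$f=F/\varepsilon$. The upper bounds follow from \eqref{eq:up}.
\end{proof}

\noindent
It remains to balance the two costs and to sample.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $T=\lfloor(\log_4d)/10\rfloor$ and $m=\sqrt{T\log T}$. If $C$ is
large enough then \eqref{eq:par} holds. Let $f$ be the sum of
independent copies of the functions in Lemmas~\ref{lem:heavy}
and~\ref{lem:light}, multiplied by a suitable constant. By
\eqref{eq:sym}, for all distinct $x,y\in X$ the ratio
$Z=|f(x)-f(y)|/\|x-y\|$ satisfies $1\le\E Z\le D$ and
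$\|Z\|_{\psi_1}\lesssim K^4$, where
$$
D\lesssim\sqrt{\frac{m\log n}T}+\sqrt{\frac{\log n\,\log m}m}
\lesssim\sqrt{\log n}\left(\frac{\log T}T\right)^{1/4}.
$$
Let $f_1,\dots,f_d$ be independent copies of $f$. By Bernstein's
inequality~\cite[Theorem 2.8.1]{ver}, the average of the $d$
corresponding copies of $Z$ differs from $\E Z$ by more than $\frac12$
with probability at most $2\exp(-\Omega(d/K^8))$. This is less than
$n^{-2}$, because $d\ge K^{10}$ and $K\ge C_0\log n$. So with positive
probability the map $x\mapsto(f_1(x),\dots,f_d(x))\in\ell_1^d$ has
distortion at most $3D$.
\end{proof}

\end{document}
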